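# Universality for the largest eigenvalue of sample covariance matrices with arbitrary population

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the largest eigenvalue of $\mathcal W=N^{-1}\Sigma^{1/2}XX^*\Sigma^{1/2}$, where $X$ is an $M\times N$ real or complex matrix with independent standardized entries whose fourth powers are uniformly integrable. The dimension $M=M(N)$ and the positive-definite matrix $\Sigma$ are arbitrary. Earlier universality theorems for general populations assume $M\asymp N$ and the edge regularity condition $\limsup\lambda_1(\Sigma)\mathbf c<1$, where $\mathbf c$ is El Karoui's parameter. We show that the necessary and sufficient condition on the spectrum of $\Sigma$ is $\sqrt N(1-\lambda_1(\Sigma)\mathbf c)\to\infty$. We also prove the Tracy–Widom limit under a single Lyapunov-type condition on $\Sigma$, which may hold at an arbitrarily slow rate. In this generality a finite fourth moment is necessary.

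## 1. Introduction

The largest eigenvalue of a sample covariance matrix is a basic statistic in principal component analysis and signal detection. To use it, one needs to know for which populations its law is insensitive to the distribution of the data. We consider
$$\mathcal W=N^{-1}\Sigma^{1/2}XX^*\Sigma^{1/2},\qquad X=(x_{ij})_{M,N},$$
where $\Sigma=\Sigma_N$ is deterministic and positive definite, with eigenvalues $\sigma_1\ge\dots\ge\sigma_M$.

For Gaussian entries and $\Sigma=I$, the Tracy–Widom laws $\mathrm{TW}_2$ and $\mathrm{TW}_1$ were obtained by Johansson [Jo] and Johnstone [Jn]. Finite-rank perturbations of $I$ cause a phase transition, described in [BBP, BV]. El Karoui [EK] and Onatski [On] treated general $\Sigma$ in the complex Gaussian case, under the edge regularity condition (1.2) below.

Under the same condition, Bao, Pan and Zhou [BPZ] extended the universality theorem of Pillai and Yin [PY] to general $\Sigma$. They assumed subexponential tails, and either diagonal $\Sigma$ or four matching moments. Lee and Schnelli [LS] identified the real limit, and Knowles and Yin [KY] removed the moment matching. Ding and Yang [DY] found the optimal tail condition; see [Ya] for nondiagonal $\Sigma$. Most recently, [CL, MFM, MYZ] allowed dependent coordinates whose quadratic forms concentrate. All these theorems require a regular edge and $M\asymp N$. Without regularity, results have been available for special populations, notably finite-rank spikes [FP, BKYY].

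In this paper we remove both requirements and determine exactly which population spectra give universality.

### 1.1. Main results

Let $\mathbf c\in(0,1/\sigma_1)$ be the unique solution of
$$\sum_{i=1}^M a_i^2=N,\qquad a_i:=\frac{\sigma_i\mathbf c}{1-\sigma_i\mathbf c}. \tag{1.1}$$
The regularity condition mentioned above is
$$\limsup_N\sigma_1\mathbf c<1. \tag{1.2}$$
Set
$$\lambda_r=\frac{N+\sum_i a_i}{\mathbf cN},\qquad L=\Big(N+\sum_i a_i^3\Big)^{1/3},\qquad \xi=\frac{\mathbf cN}{L}\big(\lambda_1(\mathcal W)-\lambda_r\big).$$
This is the normalization of [EK, BPZ].

**Condition 1.1.** The $x_{ij}$ are independent, $\mathbb Ex_{ij}=0$ and $\mathbb E|x_{ij}|^2=1$. The family $\{|x_{ij}|^4\}$ is uniformly integrable over $i,j,N$. Either $X$ and $\Sigma$ are real ($\beta=1$), or $X$ is complex with $\mathbb Ex_{ij}^2=0$ ($\beta=2$).

Nothing is assumed about $M(N)$, or about the size or eigenvectors of $\Sigma$. We write $\mathcal W^g$ and $\xi^g$ when $X$ is replaced by a standard real or complex Gaussian matrix $Y$.

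**Theorem 1.2 (Criterion for universality).**

(i) Suppose that Condition 1.1 holds and that
$$\sqrt N\,(1-\sigma_1\mathbf c)\to\infty. \tag{U}$$
Then
$$\sup_{E\in\mathbb R}\big|\mathbb P(\lambda_1(\mathcal W)\le E)-\mathbb P(\lambda_1(\mathcal W^g)\le E)\big|\to0. \tag{1.3}$$

(ii) Suppose that (U) fails, and let $\Sigma=\operatorname{diag}(\sigma_1,\dots,\sigma_M)$. Then (1.3) fails for some $X$ whose entries satisfy Condition 1.1 and are each Gaussian or bounded by a constant.

**Theorem 1.3 (Tracy–Widom limit).** Suppose that Condition 1.1 holds and that
$$\frac{a_1^3}{N+\sum_i a_i^3}\to0. \tag{T}$$
Then $\xi\Rightarrow\mathrm{TW}_\beta$.

**Theorem 1.4 (Necessity of the fourth moment).** Let the $x_{ij}$ be i.i.d. with a fixed law of mean zero, variance one and infinite fourth moment. Then there is a sequence $M(N)\to\infty$ such that, for $\Sigma=I$, (U) and (T) hold but $|\xi|\to\infty$ in probability.

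**Remark 1.5.** Condition (1.2) says that $a_1$ is bounded. Condition (U) says that $a_1=o(\sqrt N)$, while (1.1) always gives $a_1\le\sqrt N$. We have (1.2) $\Rightarrow$ (T) $\Rightarrow$ (U).

**Remark 1.6.** For finite-rank spikes, (T) is exactly the subcritical regime (Example 2.1). We do not prove that (T) is necessary for every $\Sigma$. We give no rate of convergence and do not treat dependent coordinates. For a regular edge with $M\asymp N$, the tail condition of [DY, Ya] is slightly weaker than ours. Theorem 1.4 shows that it does not suffice in general.

### 1.2. Basic notions

Multiplying $\Sigma$ by a constant does not change $a_i$, $L$ or $\xi$. Except in Section 2, we therefore normalize $\mathbf c=1$. With $A=\Sigma(I-\Sigma)^{-1}$,
$$\Sigma^{-1}=I+A^{-1},\qquad \operatorname{Tr}A^2=N,\qquad a_1\le L,\qquad N\le L^3\le N(1+a_1).$$
Our large parameter is
$$\nu:=N/L^2\le N^{1/3}\le L.$$
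Put $n=N(1-\sigma_1)^2=N/(1+a_1)^2$. Then $n^{1/3}\le\nu\le4n$, so (U) is equivalent to $\nu\to\infty$. Also (T) implies (U): either $a_1\le1$ and $n\ge N/4$, or $(L/a_1)^3\le 8n$.

For any population, the convex function
$$f_\Sigma(x)=\frac Nx+\sum_i\frac1{\sigma_i^{-1}-x},\qquad 0<x<1/\sigma_1,$$
attains its minimum $e:=N\lambda_r$ at $\mathbf c$. When $\mathbf c=1$, we have $-f_\Sigma'(x)\ge\frac34a_1^2$ for $x\le1-1/a_1$. Hence
$$f_\Sigma(x)\ge e+\tfrac34a_1^2\,(1-a_1^{-1}-x),\qquad 0<x\le1. \tag{1.4}$$

### 1.3. Sketch of the proof route

Since $\nu$ may diverge arbitrarily slowly, we cannot lose powers of $N$ or take union bounds over coordinates.

We first write $\{\xi\le s\}$ as the event that a sum of $N$ rank-one matrices lies below a deterministic matrix. We add the columns one at a time and move the spectral parameter along a line. This gives a local law that loses only powers of $\nu$. The argument is a discrete method of characteristics [AH, SW, MM]. It is related to the barrier method [BSS, SV] and to the resampling flow that [MYZ] adapts from Henheik and Knowles.

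We then swap columns as in [PY, BPZ], with two changes. The test function contains the a priori bounds as cutoffs, and the swapping stops when the local law first fails. This is why four moments suffice.

Finally, we compare a Gaussian model with a white one. Deforming $\Sigma$ to the identity is an idea of [LS], and Bernoulli interpolation appears in [KY]. Here we interpolate between two lists $(a_i)$ with nearly equal second and third power sums. This step needs no local law.

### 1.4. Notation and organization

For Hermitian matrices, $\prec$ and $\preceq$ denote the usual order, and scalars stand for multiples of $I$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_p$ for the $L^p$ norm, and $\operatorname{diag}B$ for the vector of diagonal entries of $B$. The relation $x\lesssim y$ means $|x|\le Cy$. Estimates are for large $N$.

Section 2 gives examples, and Section 3 proves the local law. Section 4 proves the main theorems, using facts about Gaussian matrices that are established in Section 5.

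## 2. Applications

**Example 2.1 (Spikes through the phase transition).** Let $M/N$ tend to a positive constant. Let all eigenvalues of $\Sigma$ equal $1$, except for $r$ larger ones, with $r$ fixed. The spikes may depend on $N$ and may have arbitrary eigenvectors. Put $\sigma_*=1+\sqrt{M/N}$. Equation (1.1) gives $L^3\asymp N+a_1^3$ and
$$(M-r)\Big(\frac{\mathbf c}{1-\mathbf c}\Big)^2=N-\sum_{i\le r}a_i^2.$$
It follows that
$$\text{(T)}\iff N^{1/3}(\sigma_*-\sigma_1)\to\infty,\qquad \text{(U)}\iff\limsup_N(\sigma_1-\sigma_*)\le0.$$
Thus the critical limits of [BBP, BV] hold for all entries satisfying Condition 1.1. The result of [FP] requires diagonal $\Sigma$ and vanishing odd moments.

**Example 2.2 (A top eigenvalue of growing multiplicity).** If $\sigma_1$ has multiplicity $k$, then $(L/a_1)^3\ge k$. So $\xi\Rightarrow\mathrm{TW}_\beta$ whenever $k\to\infty$, however slowly, and whatever the other eigenvalues are. This covers $k$ equal spikes of any strength. It also covers $\Sigma=I$ with $M,N\to\infty$ at any relative rate.

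## 3. A local law along the columns

We first record the estimates on quadratic forms that we need. For a column $x$ of $X$ and a deterministic matrix $B$, write
$$x^*Bx-\operatorname{Tr}B=Q^{d}(B)+Q^{o}(B),\qquad Q^d(B)=\sum_iB_{ii}(|x_i|^2-1).$$
The standard moment inequalities give, for deterministic $u$,
$$\|Q^d(B)\|_2\lesssim|\operatorname{diag}B|,\qquad\|Q^o(B)\|_4\lesssim\|B\|_{\rm HS},\qquad\|u^*x\|_4\lesssim|u|. \tag{3.1}$$
For Gaussian $x$ they hold in every $L^p$. Moreover, uniformly in $B$ and in the column,
$$|\operatorname{diag}B|\le2N^{-1/2}\quad\Longrightarrow\quad\mathbb P(|Q^d(B)|>1/4)=o(1/N). \tag{3.2}$$
To see this, split $|x_i|^2$ according to whether $|x_i|\le N^{1/16}$, and center both parts. The first sum has fourth moment $O(N^{-3/2})$. The second has variance $o(1/N)$ by uniform integrability.

Now assume (U) and fix $s\in\mathbb R$. Let $t=\nu^{\varepsilon_0}$, where $\varepsilon_0>0$ is a small absolute constant. With $x_j$ the columns of $X$, set
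$$b=1+\frac{\operatorname{Tr}A+sL}N,\qquad H_k=-N\Sigma^{-1}+b^{-1}\sum_{j\le k}x_jx_j^*.$$
Then $\{\xi\le s\}=\{H_N\preceq0\}$. Define
$$\omega=\frac{(1+\mathrm i)t}L,\qquad z_0=N(\omega-1),\qquad G_0=(z_0-H_0)^{-1}=\frac1NA(1+\omega A)^{-1},$$
$$g=\operatorname{Tr}G_0,\qquad v=\frac1{b-g},\qquad z_k=z_0+kv,\qquad G_k=(z_k-H_k)^{-1}.$$
Finally, put $\rho=-\operatorname{Im}v$, $\ell=\operatorname{Im}z_N/\rho$ and $\tau_k=\ell+N-k$. Then $\operatorname{Im}z_k=\rho\tau_k$.

**Lemma 3.1.** We have $|v|\le1$, $|v-1|\lesssim t/L$, $\rho\asymp t/L$, $\ell\ge L^2/2$ and $|z_N|\lesssim t^2L$. Also
$$\|G_0\|_{\rm HS}\le N^{-1/2},\qquad \|\operatorname{Im}G_0\|_{\rm HS}\le\mathfrak d:=tL/N.$$

*Proof.* Use $A(1+\omega A)^{-1}=A-\omega A^2+\omega^2A^3(1+\omega A)^{-1}$ and $|1+\omega a_i|\ge1$. This gives
$$1/v=1+\omega+O(t^2L/N).$$
The error is $o(t/L)$, so the bounds on $v$ and $\rho$ follow. Since $z_N=N(\omega-1+v)$, we get $|z_N|\lesssim t^2(N/L^2+L)\lesssim t^2L$.

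Let $\mu=N^{-1}\sum_ia_i^2|1+\omega a_i|^{-2}\le1$. Then $\rho=|v|^2\mu t/L$, and so
$$\ell=N\Big(\frac1{|v|^2\mu}-1\Big)\ge N(|v|^{-2}-1)+N(1-\mu).$$
Here $|v|^{-2}-1\ge1/(2L)$. Since $a_i\le L$, we also have $1-|1+\omega a_i|^{-2}\ge a_i/(2L)$. Therefore $\ell\ge(N+\operatorname{Tr}A^3)/(2L)=L^2/2$.

The last two bounds follow from $\operatorname{Tr}A^2=N$ and $\operatorname{Tr}A^4\le L^4$. ∎

In particular $\rho^2\ell\gtrsim t^2$, $\tau_0/\ell\le1+2\nu$ and $\mathfrak d=o(N^{-1/2})$. With $\theta=1/\log\nu$, define
$$\Delta_k=\operatorname{Tr}G_k-g,\qquad Z_k=\frac t\rho\Big(\frac{\tau_k}\ell\Big)^{1+\theta}\Delta_k,\qquad U_k=\frac{\operatorname{diag}(G_k-G_0)}{\mathfrak d},$$
and $D_k=\max(|Z_k|,|U_k|)$.

We have $G_k^*G_k=-\operatorname{Im}G_k/(\rho\tau_k)$ and $-\operatorname{Im}g=\rho/|v|^2$. Hence $D_k\le1$ implies
$$|\Delta_k|\le\frac\rho t,\qquad\|G_k\|_{\rm HS}^2\le\frac{1+C/t}{\tau_k},\qquad|\operatorname{diag}G_k^*G_k|\le\frac{2\mathfrak d}{\rho\tau_k}\lesssim\frac1N,\qquad|\operatorname{diag}G_k|\le\frac{1+o(1)}{\sqrt N}. \tag{3.3}$$

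**Theorem 3.2 (Local law).**

(i) $\mathbb P(\max_{k\le N}D_k\le t^{-1/2})\to1$.

(ii) Suppose that $H_{k_0}$ is given, that $D_{k_0}\le t^{-1/2}$, and that all later columns are standard Gaussian. Then $\mathbb P(\max_{k_0\le k\le N}D_k>1)\le\nu^{-3}$, uniformly in $k_0$ and $H_{k_0}$.

*Proof.* In case (i), take $k_0=0$ and $p=2$. In case (ii), take $p=8/\varepsilon_0$.

*Step 1: one column.* Condition on $H_k$ with $D_k\le1$. Drop the index $k$ and write $x=x_{k+1}$. Put $h=1/(\rho\tau)$, so that $\|G\|\le h\lesssim t^{-1}\tau^{-1/2}$. Let
$$\tilde G=(z_{k+1}-H_k)^{-1}=G-vG\tilde G,\qquad q=x^*\tilde Gx-g.$$
Then $\tilde G^*\tilde G\preceq(1+Ch)G^*G$. Since $b-x^*\tilde Gx=(1-vq)/v$, the Sherman–Morrison formula gives
$$G_{k+1}-G_k=v(\tilde Gxx^*\tilde G-\tilde G^2)-v^2G\tilde G^2+v^2\phi\,\tilde Gxx^*\tilde G,\qquad\phi=\frac q{1-vq}. \tag{3.4}$$

We modify (3.4) by replacing $q$, inside $\phi$, with its projection onto the disc $\{|q|\le1/2\}$. Now $\phi$ is a Lipschitz function of $q$, with $|\phi|\le\min(1,2|q|)$ and $|\phi-q|\lesssim|q|^2$. Write $\delta\Delta$ and $\delta U$ for the modified increments. By (3.1) and (3.3),
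$$\mathbb Eq=\Delta+O(\tau^{-1}),\qquad\|q-\mathbb Eq\|_p\lesssim\tau^{-1/2},\qquad\|\tilde G^2\|_{\rm HS}\lesssim h\tau^{-1/2}.$$

The trace of (3.4) is
$$\delta\Delta=v(1+v\phi)(x^*\tilde G^2x-\operatorname{Tr}\tilde G^2)-v^2\operatorname{Tr}G\tilde G^2+v^2\phi\operatorname{Tr}\tilde G^2.$$
By Cauchy–Schwarz, the first term has mean $O(h\tau^{-1/2}(|\Delta|+\tau^{-1/2}))$. The second term is $O(h/\tau)$. For the third, use $|\operatorname{Tr}\tilde G^2|\le(1+C/t)/\tau$ and $\mathbb E\phi=\Delta+O(\tau^{-1}+|\Delta|^2)$. Altogether,
$$|\mathbb E\,\delta\Delta|\le\frac{1+C/t}\tau|\Delta|+\frac{Ch}\tau,\qquad\|\delta\Delta-\mathbb E\,\delta\Delta\|_p\lesssim h\tau^{-1/2}. \tag{3.5}$$

For the diagonal, $\tilde G$ is normal, so (3.1) gives $\|(\tilde Gx)_i(x^*\tilde G)_i\|_p\lesssim(G^*G)_{ii}$. Thus the $(i,i)$ entry of (3.4) has $L^p$ norm $O((G^*G)_{ii})$, and its mean is $O((\|\phi\|_2+h)(G^*G)_{ii})$. By (3.3) and Minkowski's inequality,
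$$|\mathbb E\,\delta U|\lesssim h(\rho/t+\tau^{-1/2}),\qquad\|\delta U\|_p\lesssim h. \tag{3.6}$$

*Step 2: summation.* Let the level be $t^{-1/2}$ in case (i) and $1$ in case (ii). Run the modified recursion from $k_0$. Freeze $(Z,U)$ as soon as $D_k$ exceeds the level or a step with $|q|>1/2$ has been made.

Since $C/t\le\theta$, we have
$$\Big(1+\frac{1+C/t}\tau\Big)\Big(1-\frac1\tau\Big)^{1+\theta}\le1.$$
Also $(\tau_k/\ell)^\theta\lesssim1$. With $\mathbb E_k$ denoting expectation given the past, (3.5) yields
$$|\mathbb E_kZ_{k+1}|\le|Z_k|+\frac C{t\tau_k},\qquad\|Z_{k+1}-\mathbb E_kZ_{k+1}\|_p\lesssim\frac1{t\sqrt{\tau_k}}.$$

If $V,W$ take values in a Hilbert space and $\mathbb E[W\mid V]=0$, then
$$\|V+W\|_p^2\le\|V\|_p^2+C_p\|W\|_p^2.$$
This follows from Taylor's formula for $|\cdot|^p$ and Hölder's inequality. Apply it inductively and use $\sum_k\tau_k^{-1}\lesssim\log\nu$. For the frozen process we obtain
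$$\|Z_N\|_p\le|Z_{k_0}|+C_p\,t^{-1}\log\nu.$$
The same bound holds for $U$ by (3.6), because $\sum_k\rho^{-1}\tau_k^{-3/2}\lesssim t^{-1}$ and $\sum_k(\rho\tau_k)^{-2}\lesssim t^{-2}$.

By Markov's inequality, the level is exceeded with probability $O(t^{-1}\log^2\nu)$ in case (i). In case (ii) the probability is $O(t^{-p/2})=O(\nu^{-4})$.

*Step 3: the modification is rarely used.* If $D_k\le1$, then $\mathbb Eq=o(1)$ and
$$|\operatorname{diag}\tilde G|\le|\operatorname{diag}G|+C|\operatorname{diag}G^*G|\le2N^{-1/2}.$$
By (3.1) and (3.2), $\mathbb P(|q|>1/2)\lesssim\tau_k^{-2}+o(1/N)$. The sum over $k$ is $o(1)$. For Gaussian columns the probability is $O(\tau_k^{-5})$, and the sum is $O(\ell^{-4})=O(\nu^{-8})$. ∎

## 4. Universality for the largest eigenvalue

The main results follow from the next two theorems. The first is proved later in this section, and the second in Section 5.

**Theorem 4.1 (Comparison).** Under Condition 1.1 and (U), for fixed $s\in\mathbb R$ and $\varepsilon>0$,
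$$\mathbb P(\xi^g\le s-\varepsilon)-o(1)\le\mathbb P(\xi\le s)\le\mathbb P(\xi^g\le s+\varepsilon)+o(1).$$

**Theorem 4.2 (Gaussian matrices).**

(i) Under (T), $\xi^g\Rightarrow\mathrm{TW}_\beta$.

(ii) For every $\delta>0$ there is $C$ such that $\mathbb P(|\xi^g|>C)\le\delta$ for all $N\ge C$ and all $M,\Sigma$.

(iii) As $N\to\infty$, no subsequential limit law of $\xi^g$ has an atom.

By invariance, $N\lambda_1(\mathcal W^g)$ has the law of $\lambda_1(K)$, where
$$K=\sum_i\sigma_iy_iy_i^*=K_0+\sigma_1y_1y_1^*.$$
Here the $y_i$ are independent standard Gaussian vectors of dimension $N$.

*Proof of Theorems 1.2(i) and 1.3.* By Theorem 4.2, every subsequence has a further subsequence along which $\xi^g$ converges to a continuous law. By Theorem 4.1, $\xi$ has the same limit. Pólya's theorem then gives (1.3). Under (T), the limit is $\mathrm{TW}_\beta$. ∎

*Proof of Theorem 1.2(ii).* Pass to a subsequence on which $a_1\ge\alpha\sqrt N$, with $\alpha>0$. Let all rows of $X$ except the first be Gaussian. Let the first row $x^*$ have i.i.d. entries that vanish with probability $1-1/\kappa$. Otherwise they are uniform on $\sqrt\kappa\,\{\pm1\}$ if $\beta=1$, and on $\sqrt\kappa\,\{\pm1,\pm\mathrm i\}$ if $\beta=2$.

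Since $K_0$ is rotation invariant, $N\lambda_1(\mathcal W)$ has the law of
$$\lambda_1\big(K_0+\sigma_1|x|^2|y_1|^{-2}\,y_1y_1^*\big).$$
Fix $u>2/\alpha$. If $\kappa$ is large, the central limit theorem shows that $|x|^2/|y_1|^2\ge1+2u/\sqrt N$ with probability at least $1/3$. On this event, the matrix dominates the Gaussian model $\hat K$ in which $\sigma_1$ is replaced by $\hat\sigma=\sigma_1(1+2u/\sqrt N)$.

The parameters of this model satisfy
$$(1+2u/\sqrt N)^{-1}\le\hat{\mathbf c}\le1/\hat\sigma\le1+(\alpha^{-1}-u)/\sqrt N.$$
Hence $\hat L/\hat{\mathbf c}\le2\sqrt N$. By (1.4),
$$\hat e\ge f_\Sigma(\hat{\mathbf c})\ge e+\tfrac34\alpha^2(u-2/\alpha)\sqrt N.$$
Apply Theorem 4.2(ii) with $\delta=1/20$ to $K$ and $\hat K$, and take $u$ large. We get
$$\mathbb P\big(N\lambda_1(\mathcal W)>e+2C\sqrt N\big)\ge\tfrac14,\qquad \mathbb P\big(N\lambda_1(\mathcal W^g)>e+2C\sqrt N\big)\le\tfrac1{20}.$$
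So (1.3) fails. ∎

*Proof of Theorem 1.4.* First fix $M$. Then $\xi$ is an affine function of $\lambda_1(B)$, where $B=N^{-1/2}(XX^*-N)$, with bounded intercept and slope of order one. The off-diagonal entries of $B$ are tight.

Let $\varphi$ be the characteristic function of $|x_{11}|^2$. This variable has infinite variance, so $(1-|\varphi(u)|^2)/u^2\to\infty$ as $u\to0$ by Fatou's lemma. Esseen's concentration inequality gives, for each fixed $C$,
$$\mathbb P(|B_{ii}|\le C)\lesssim\int_{-1}^1|\varphi(u/\sqrt N)|^N\,du\to0.$$
Since $\lambda_1(B)-\max_iB_{ii}$ is tight, $|\xi|\to\infty$ in probability. A diagonal argument now provides $M(N)\to\infty$ with the same property. Conditions (T) and (U) hold by Example 2.2. ∎

We turn to Theorem 4.1 and use the notation of Section 3. Fix $\varepsilon\in(0,1)$ and $z\in\{0,\varepsilon L\}$. For a Hermitian matrix $H\prec z$, put
$$R=(z-H)^{-1},\qquad T_1(H)=L(\operatorname{Tr}R-b+1),\qquad T_2(H)=L^2\operatorname{Tr}R^2.$$
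Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
$$\Psi_z(H)=\chi(T_1/t^5)\,\chi(T_2/t^5)\,\mathbf 1(H\prec z).$$
Below, the exponent $C$ in $t^C$ is absolute. In particular it does not depend on $\varepsilon_0$.

**Lemma 4.3.** Let $x$ be a column of $X$, and let $y$ be standard Gaussian. For a deterministic Hermitian $H$, put
$$\mathcal E(H)=\big|\mathbb E\Psi_z(H+b^{-1}xx^*)-\mathbb E\Psi_z(H+b^{-1}yy^*)\big|.$$
Then $\mathcal E(H)\le t^CL^{-2}$. If $H$ is a value of $H_{N-1}$ for which $D_{N-1}\le1$, then $\mathcal E(H)=o(1/N)$, uniformly in $H$ and in the column.

*Proof.* If $\Psi_z$ vanishes on all positive rank-one perturbations of $H$, there is nothing to prove. Otherwise, monotonicity and interlacing give $H\prec z$ and $|T_1(H)|+T_2(H)\le t^C$. Put $B_j=L^{j-1}R^j$ for $j=1,2,3$, and
$$q_1=x^*B_1x-b+1,\qquad q_2=x^*B_2x,\qquad q_3=x^*B_3x.$$
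Then $\|B_j\|_{\rm HS}\le t^C/L$, and $\bar q=\mathbb Eq$ satisfies $|\bar q|\le t^C/L$.

When $q_1<1$, we have $H+b^{-1}xx^*\prec z$. In that case the perturbation increases $T_1$ and $T_2$ by
$$\frac{q_2}{1-q_1}\qquad\text{and}\qquad\frac{2q_3}{1-q_1}+\frac{q_2^2}{(1-q_1)^2},$$
respectively. Replace $1/(1-q_1)$ by a smooth function with values in $[1/2,3]$ that agrees with it on $[-1/2,1/2]$ and is constant outside $[-1,1]$. This produces $\Phi:\mathbb R^3\to[0,1]$ with three properties:

- $\Psi_z(H+b^{-1}xx^*)=\Phi(q)$ whenever $|q_1|\le1/2$;
- the derivatives of $\Phi$ up to order four are at most $t^C$;
- $\Phi(q_1,0,0)$ does not depend on $q_1$.

Chebyshev's inequality and a second-order Taylor expansion show that both expectations equal $\Phi(\bar q)+O(t^CL^{-2})$. This proves the first claim.

Now suppose $D_{N-1}\le1$, and write $G=G_{N-1}$. Since $|z-z_{N-1}|\lesssim t^2L$ and $\|R\|\le t^C/L$, we have $R\preceq t^C(G^*G)^{1/2}$. Use (3.3) and $R-G=(z_{N-1}-z)RG$. We obtain
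$$|\operatorname{diag}B_1|\le2N^{-1/2},\qquad|\operatorname{diag}B_2|+|\operatorname{diag}B_3|\le t^CL/N=t^C(\nu N)^{-1/2}. \tag{4.1}$$
By (3.1), (3.2) and $L\ge N^{1/3}$, it follows that $\mathbb P(|q_1|>1/2)=o(1/N)$. So it suffices to compare the values of $\mathbb E\Phi(q)$.

Write $q=r+d$, where $d_j=Q^d(B_j)$, $w_j=Q^o(B_j)$ and $r=\bar q+w$. A prime denotes the last two coordinates of a vector. The functions $\partial_1\Phi$ and $\partial_1^2\Phi$ vanish where $q'=0$. Expanding first in $d_1$ and then in $d'$ therefore gives
$$|\Phi(r+d)-\Phi(r)-\nabla\Phi(r)\cdot d|\le t^C\big(|r'|\min(d_1^2,|d_1|)+|d_1||d'|+|d'|^2\big).$$
Note that $\|\min(d_1^2,|d_1|)\|_{4/3}\le\|d_1\|_2^{3/2}$. By Hölder's inequality, (3.1) and (4.1), the right side has expectation at most
$$t^C\big(L^{-1}N^{-3/4}+\nu^{-1/2}N^{-1}\big).$$

Next, $\mathbb Ed=0$ and $\mathbb Ew_jd_k=0$. Expanding $\nabla\Phi$ around $\bar q$ gives
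$$|\mathbb E\nabla\Phi(r)\cdot d|\le t^C\|w\|_4^2\|d\|_2\le t^CL^{-2}N^{-1/2}.$$

Finally, expand $\Phi(\bar q+w)$ to third order. The remainder has expectation $O(t^CL^{-4})$. The first two moments of $w$ agree with the Gaussian ones. In a third moment, the six indices must form three pairs or two triples. Terms with three pairs agree with the Gaussian ones. Since $B_j\succeq0$, the terms with two triples contribute at most
$$C|\operatorname{diag}B_j|\,\|B_k\|_{\rm HS}\|B_l\|_{\rm HS}\le t^CN^{-1/2}L^{-2}.$$

Because $L\ge N^{1/3}\ge\nu$, all these errors are at most $t^C\nu^{-1/4}/N$. This is $o(1/N)$ when $\varepsilon_0$ is small. ∎

*Proof of Theorem 4.1.* Let $H_N^g$ be the Gaussian version of $H_N$. We first show that
$$\mathbb E\Psi_z(H_N)-\mathbb E\Psi_z(H_N^g)\to0. \tag{4.2}$$
Write $y_j$ for the columns of $Y$, and put
$$F_k(H)=\mathbb E\Psi_z\Big(H+b^{-1}\sum_{j>k}y_jy_j^*\Big).$$
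Let $k_*$ be the first $k$ with $D_k>t^{-1/2}$, or $N$ if there is none. By Theorem 3.2(i), the left side of (4.2) equals
$$o(1)+\sum_{k=1}^N\mathbb E\,\mathbf 1(k_*\ge k)\big(F_k(H_k)-F_{k-1}(H_{k-1})\big).$$
Condition on $x_1,\dots,x_{k-1}$ with $k_*\ge k$. The $k$th term is then at most $\mathbb E\,\mathcal E(H)$ in absolute value, where $H$ is $H_{k-1}$ continued by $N-k$ Gaussian columns. By Theorem 3.2(ii) and Lemma 4.3, this is at most
$$o(1/N)+\nu^{-3}t^CL^{-2}=o(1/N).$$
This proves (4.2).

Next we check that the cutoffs are harmless. Suppose that $D_N\le1$ and $H_N\preceq z-\varepsilon L$. Then $R\preceq Ct^2(G_N^*G_N)^{1/2}$, so $T_2\lesssim t^4$ by (3.3). Moreover,
$$|\operatorname{Tr}R-b+1|\le|z-z_N|\,\|R\|_{\rm HS}\|G_N\|_{\rm HS}+|\Delta_N|+|1/v-1|\lesssim t^4/L.$$
Thus $\Psi_z(H_N)=1$. The same holds for $H_N^g$. Using (4.2) with $z=0$ and with $z=\varepsilon L$, we get
$$\mathbb P(H_N^g\preceq-\varepsilon L)-o(1)\le\mathbb P(\xi\le s)\le\mathbb P(H_N^g\preceq\varepsilon L)+o(1).$$

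The event $H_N^g\preceq\pm\varepsilon L$ is the event $\|Y^*\Sigma_\pm Y\|\le bN$, where $\Sigma_\pm=(\Sigma^{-1}\pm\varepsilon L/N)^{-1}$. Also
$$\|Y^*(\Sigma_\pm-\Sigma)Y\|\le2\varepsilon L\,\|\Sigma Y\|^2/N.$$
We have $\|\Sigma\|\le1$ and $\operatorname{Tr}\Sigma^2\le N$. Chevet's inequality and Gaussian concentration therefore give $\|\Sigma Y\|^2\le CN$ with probability tending to one, with $C$ absolute. The theorem follows with $2C\varepsilon$ in place of $\varepsilon$. ∎

## 5. Gaussian matrices with arbitrary population

In this section we prove Theorem 4.2. For a finite list $\mathbf a=(a_i)$ of positive numbers, put $p_j(\mathbf a)=\sum_ia_i^j$ and
$$J(\mathbf a)=\sum_i\Big(\frac{a_i}{1+a_i}y_iy_i^*-a_i\Big)-N.$$
For the list (1.1), $J(\mathbf a)=K-e$, and we may take $\xi^g=\lambda_1(J(\mathbf a))/L$.

For an $N\times N$ Hermitian matrix $J\prec sL$, we now write
$$S=S(s)=L(sL-J)^{-1},\qquad T_1=\operatorname{Tr}S-L,\qquad T_j=\operatorname{Tr}S^j\quad(j\ge2).$$
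Let $\mathcal F$ be the class of functions
$$\Psi(J)=\psi(T_1,\dots,T_k)\,\mathbf 1(J\prec sL),\qquad k\ge2,\quad\psi\in C_c^\infty(\mathbb R^k).$$

**Lemma 5.1.** For $\Psi\in\mathcal F$ there are $\Psi_2,\Psi_3\in\mathcal F$ and $\alpha_0>0$ with the following property. For every Hermitian $J$ and every $u=\alpha L$ with $0\le\alpha\le\alpha_0$,
$$\mathbb E\Psi\Big(J+\frac u{1+u}yy^*-u\Big)=\Psi(J)+\alpha^2\Psi_2(J)+\alpha^3\Psi_3(J)+O(\alpha^4).$$
The constants, and the smooth functions defining $\Psi_2$ and $\Psi_3$, depend only on $\psi$ and $\beta$.

*Proof.* Call the perturbed matrix $J_\alpha$. Suppose that $\Psi(J_\alpha)\ne0$ for some $y$. Monotonicity and interlacing then bound $|T_1|+T_2$ for $J-u$. If $\alpha_0$ is small, it follows that
$$J\prec sL,\qquad|T_1(J)|+T_2(J)\le C. \tag{5.1}$$
The functions $\Psi_2,\Psi_3$ constructed below are supported in the support of $\Psi$. So all terms vanish unless (5.1) holds, and we assume it.

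Put $\tilde S=S(1+\alpha S)^{-1}$ and $q=y^*\tilde Sy-L$. If $\alpha q<1$, then $J_\alpha\prec sL$ and
$$L(sL-J_\alpha)^{-1}=\tilde S+\frac{\alpha\,\tilde Syy^*\tilde S}{1-\alpha q}. \tag{5.2}$$
By (5.1), the variable $V=|y^*Sy-L|+y^*S^2y$ has bounded moments of all orders. On the event $\alpha V\le1/2$, formula (5.2) applies throughout $[0,\alpha]$. There the first four derivatives of $\Psi(J_\alpha)$ in $\alpha$ are at most $C(1+V)^C$. Expand to third order at $0$. The remainder and the complementary event both cost $O(\alpha^4)$.

Each Taylor coefficient is a combination of derivatives of $\psi$ at $(T_j(J))_j$. The multipliers are fixed polynomials in $y^*Sy-L$, and in $y^*S^jy$ and $T_j$ for $j\ge2$. The joint cumulants of these Gaussian quadratic forms are multiples of the $T_j$. Hence the expected coefficients belong to $\mathcal F$; cutoffs in the additional variables are free, since $T_j\le T_2^{j/2}$.

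The first coefficient is $\sum_j j\,\partial_j\psi\cdot(y^*S^{j+1}y-T_{j+1})$, which has mean zero. ∎

**Lemma 5.2.** Let $\Psi\in\mathcal F$. Suppose that $p_2(\mathbf a)=p_2(\mathbf a')$ and that all entries of both lists are $o(L)$, uniformly. Then
$$|\mathbb E\Psi(J(\mathbf a))-\mathbb E\Psi(J(\mathbf a'))|\lesssim\frac{|p_3(\mathbf a)-p_3(\mathbf a')|}{L^3}+\frac{p_4(\mathbf a)+p_4(\mathbf a')}{L^4}.$$

*Proof.* Form a random list by keeping each entry of $\mathbf a$ with probability $1-r$ and each entry of $\mathbf a'$ with probability $r$, independently. Let $J_r$ be its matrix. For an entry $u=\alpha L$, let $J_r^{(u)}$ be the matrix with that entry omitted.

By Lemma 5.1, $\frac d{dr}\mathbb E\Psi(J_r)$ is the sum over $u\in\mathbf a'$, minus the sum over $u\in\mathbf a$, of
$$\alpha^2\mathbb E\Psi_2(J_r^{(u)})+\alpha^3\mathbb E\Psi_3(J_r^{(u)})+O(\alpha^4).$$
Applying the same lemma to $\Psi_2$ and $\Psi_3$ gives $\mathbb E\Psi_j(J_r^{(u)})=\mathbb E\Psi_j(J_r)+O(\alpha^2)$. The quadratic terms therefore cancel. Integrate over $r\in[0,1]$. ∎

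The reference model is the white Wishart matrix $K'=\sum_{i\le m}y_iy_i^*$. Put
$$\lambda_\pm=(\sqrt N\pm\sqrt m)^2,\qquad\gamma=\lambda_+^{2/3}(Nm)^{-1/6},\qquad\sigma'=\frac{\sqrt N}{\sqrt N+\sqrt m}.$$
By [RRV, Theorem 1.4], whenever $\min(m,N)\to\infty$,
$$(\lambda_1(K')-\lambda_+)/\gamma\Rightarrow\mathrm{TW}_\beta. \tag{5.3}$$
We also need the following bound. It comes from the first loop equation, in the spirit of [BMP].

**Lemma 5.3.** Let $\min(m,N)\to\infty$, $z=\lambda_++s\gamma$ and $w=\operatorname{Tr}(z-K')^{-1}$. Uniformly for bounded $s$,
$$\mathbb E\,\mathbf 1(\lambda_1(K')\le z-\gamma)\,(w-\sigma')^2\lesssim\gamma^{-2}.$$

*Proof.* Put
$$P=zw^2-(z+N-m)w+N=z(w-w_*)^2-\frac{(z-\lambda_+)(z-\lambda_-)}{4z},\qquad w_*=\frac{z+N-m}{2z}.$$
Let $\zeta\ge0$ be smooth, equal to $1$ below $z-\gamma$ and to $0$ above $z-\gamma/2$, with $|\zeta'|\lesssim1/\gamma$.

For $m\ge N$, the eigenvalues of $K'$ have density proportional to
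$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i\lambda_i^{\beta(m-N+1)/2-1}e^{-\beta\lambda_i/2}.$$
Integrating by parts along the vector field $\zeta(\lambda_1)\big(\lambda_i/(z-\lambda_i)\big)_i$ gives
$$\mathbb E\,\zeta(\lambda_1)\Big[\frac\beta2P+\Big(1-\frac\beta2\Big)\sum_i\frac{\lambda_i}{(z-\lambda_i)^2}\Big]=-\mathbb E\frac{\lambda_1\zeta'(\lambda_1)}{z-\lambda_1}.$$
Since $\beta\le2$, we obtain $\mathbb E\zeta(\lambda_1)P\le Cz/\gamma^2$. This also holds for $m<N$, because $P$ is unchanged when we pass to the $m\times m$ companion matrix and exchange $m$ and $N$.

Finally, $\gamma\lesssim\sqrt{Nm}$ and $\gamma^2\lesssim\lambda_+$. Hence $|(z-\lambda_+)(z-\lambda_-)|/z^2\lesssim\gamma^{-2}$ and $|w_*-\sigma'|\lesssim\gamma/\lambda_+\lesssim\gamma^{-1}$. The claim follows. ∎

*Proof of Theorem 4.2(i).* Let $\mathbf a$ be the list (1.1). Put
$$m=\lceil N^3/p_3(\mathbf a)^2\rceil\ge N/a_1^2\to\infty.$$
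Let $\mathbf a'$ consist of $m$ copies of $\sqrt{N/m}$, which is at most $a_1$. Then $p_2(\mathbf a')=N$ and $p_3(\mathbf a')=(1+o(1))p_3(\mathbf a)$. Both fourth power sums are at most $a_1L^3=o(L^4)$.

Write $J=J(\mathbf a)$ and $J'=J(\mathbf a')$. Lemma 5.2 gives
$$\mathbb E\Psi(J)-\mathbb E\Psi(J')\to0\qquad\text{for all }s\text{ and all }\Psi\in\mathcal F. \tag{5.4}$$
Moreover, $J'=\sigma'(K'-\lambda_+)$ and $\sigma'\gamma=(1+o(1))L$. So $\lambda_1(J')/L\Rightarrow\mathrm{TW}_\beta$ by (5.3).

We have $T_2(s)\le T_1(s-1)-T_1(s)$ whenever both sides are defined. By Lemma 5.3 and (5.3), for each $\delta>0$ there are therefore $s_0$ and $C$ with
$$\liminf_N\mathbb P\big(J'\prec s_0L,\ |T_1(s_0)|+T_2(s_0)\le C\big)\ge1-\delta. \tag{5.5}$$
By (5.4), the same holds for $J$, with a larger $C$.

If a matrix lies below both $s_0L$ and $(s-\varepsilon)L$, then
$$S(s)\preceq(1+|s-s_0|/\varepsilon)S(s_0),\qquad T_1(s)-T_1(s_0)=(s_0-s)\operatorname{Tr}S(s)S(s_0). \tag{5.6}$$
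Given $s$ and $\varepsilon$, we can therefore choose $\Psi\in\mathcal F$ with $0\le\Psi\le1$ that equals $1$ on all matrices below $(s-\varepsilon)L$ obeying the bounds in (5.5). Now (5.4) gives
$$\mathbb P(J\preceq(s-\varepsilon)L)\le\mathbb P(J'\prec sL)+\delta+o(1).$$
The same inequality holds with $J$ and $J'$ exchanged. This proves (i). ∎

We need a uniform version of this conclusion. Let
$$\mathcal B(m)=\{|\xi^g|<m,\ |T_1(m)|+T_2(m)\le m^2\}.$$
By (i), (5.5) and (5.6), under (T) we have $\mathbb P(\mathcal B(m_N))\to1$ whenever $m_N\to\infty$. Arguing by contradiction, for each $\delta>0$ there is $m\ge4$ such that
$$N\ge m\ \text{ and }\ (L/a_1)^3\ge m/8\quad\Longrightarrow\quad\mathbb P(\mathcal B(m))\ge1-\delta. \tag{5.7}$$

We also use the Carbery–Wright inequality [CW]. A nonzero real polynomial $Q$ of degree at most two in Gaussian variables satisfies $\mathbb P(|Q|\le\eta\|Q\|_2)\le C\sqrt\eta$, with $C$ absolute.

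*Proof of Theorem 4.2(ii).* Fix $\delta$, and take $m$ from (5.7). Constants may now depend on $\delta$. We introduce two auxiliary populations:

- $\Sigma^+$ is obtained by adding $m$ copies of $\sigma_1$ to the spectrum of $\Sigma$;
- $\Sigma^-$ is obtained by replacing $\sigma_1$ with $m$ copies of $\sigma$, where $\sigma^{-1}=\sigma_1^{-1}+L^{-1}$.

Put $a(x)=x/(1-x)$. For $0<x\le1$, we have $a(\sigma_ix)\le xa_i$ and $a(\sigma x)\ge\frac12a(\sigma_1x)$. Hence
$$(m+1)^{-1/2}\le\mathbf c^\pm\le1,\qquad(L^\pm/a_1^\pm)^3\ge m/8,\qquad L^\pm\le(m+1)^{1/3}L.$$
Furthermore,
$$e^+\le f_{\Sigma^+}(1)\le e+mL,\qquad e^-\ge f_\Sigma(\mathbf c^-)\ge e.$$
Let $K^\pm$ be the corresponding Gaussian matrices. By (5.7), each of the bounds
$$\lambda_1(K^+)\le e+CL,\qquad\lambda_1(K^-)\ge e-CL$$
holds with probability at least $1-\delta$. Coupling so that $K\preceq K^+$ gives the upper bound on $\xi^g$.

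For the lower bound, write $K^-=K_0+\sigma\mathbf Y\mathbf Y^*$, where $\mathbf Y$ is an $N\times m$ Gaussian matrix with first column $y_1$. Put $R_0(z)=(z-K_0)^{-1}$. Fix $z,h>0$ and let $R=R_0(z+h)$.

Condition on $K_0\prec z$. By the Chebyshev and Carbery–Wright inequalities, with probability at least $1-2\delta$,
$$\|\mathbf Y^*R\mathbf Y-\operatorname{Tr}R\|\le C_1\|R\|_{\rm HS},\qquad y_1^*R^2y_1\ge c_1\|R\|_{\rm HS}^2.$$
If also $\lambda_1(K)\le z$, then $y_1^*R_0(z)y_1\le1/\sigma_1$. Since $R_0(z)\succeq R+hR^2$, we get
$$\|\mathbf Y^*R\mathbf Y\|\le\frac1{\sigma_1}-c_1h\|R\|_{\rm HS}^2+2C_1\|R\|_{\rm HS}\le\frac1{\sigma_1}+\frac{C_1^2}{c_1h}.$$
For $h=C_1^2L/c_1$ the right side equals $1/\sigma$, so $\lambda_1(K^-)\le z+h$. Taking $z=e-(C+1)L-h$ gives $\mathbb P(\lambda_1(K)\le z)\le3\delta$. This bound is trivial if $z\le0$. ∎

*Proof of Theorem 4.2(iii).* By (i), we may pass to a subsequence on which $a_1\ge\alpha L$, with $\alpha>0$. Fix $\delta>0$ and let $s$ range over a bounded set. Constants may depend on $\alpha$, $\delta$ and this set. Put $z=e+sL$ and $y=y_1$.

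By (1.4) and $f_\Sigma(\mathbf c^+)\le e^+\le e+mL$, we have $1-\mathbf c^+\lesssim1/L$. Hence $L^+\ge a_1^+\gtrsim L$.

Apply (5.7) to $\Sigma^+$. The difference $K^+-K_0$ is positive semidefinite of rank at most $m+1$, so interlacing transfers the resulting bounds to $K_0$. Increasing the spectral parameter by $O(L)$ preserves them. Thus there is a deterministic $z^+\in[z+L,z+CL]$ such that, with probability at least $1-\delta$,
$$K_0\prec z^+,\qquad\operatorname{Tr}R_0(z^+)\ge1-C/L,\qquad\|R_0(z^+)\|_{\rm HS}\le C/L.$$
Let $\mathbf u$ be a unit top eigenvector of $K_0$. Outside a further event of probability $3\delta$,
$$y^*R_0(z^+)y\ge1-C/L,\qquad|\mathbf u^*y|^2\ge c,\qquad y^*R_0(z)^2y\le\delta^{-1}\|R_0(z)\|_{\rm HS}^2.$$

Suppose that all these bounds hold and that $s-\varepsilon<\xi^g\le s$. Then almost surely $K_0\prec z$, and
$$y^*R_0(z)y\le1/\sigma_1=1+1/a_1\le1+C/L.$$
Subtracting the bound at $z^+$ gives $y^*R_0(z)R_0(z^+)y\le C/L^2$. Keeping only the component along $\mathbf u$, we find $z-\lambda_1(K_0)\ge c'L$. Consequently $\|R_0(z)\|_{\rm HS}\le C/L$.

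For $\varepsilon\le c'/2$, the inequality $\xi^g>s-\varepsilon$ gives
$$1/\sigma_1<y^*R_0(z-\varepsilon L)y\le y^*R_0(z)y+2\varepsilon L\,y^*R_0(z)^2y.$$
Therefore
$$|y^*R_0(z)y-1/\sigma_1|\le C\varepsilon\|R_0(z)\|_{\rm HS}.$$
Given $K_0$, the quadratic form has variance at least $\|R_0(z)\|_{\rm HS}^2$. By the Carbery–Wright inequality, this last event has probability at most $C\sqrt\varepsilon$. Hence
$$\mathbb P(s-\varepsilon<\xi^g\le s)\le4\delta+C\sqrt\varepsilon,$$
uniformly for bounded $s$. Letting $\varepsilon\to0$ and then $\delta\to0$ excludes atoms. ∎
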